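\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd,amsthm}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}

\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{thm}{Theorem}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}{Lemma}[thm]

\theoremstyle{definition}
\newtheorem{df}{Definition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\CAlg}{\operatorname{CAlg}}
\newcommand{\Coalg}{\operatorname{Coalg}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\hur}{\operatorname{hur}}
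\newcommand{\op}{\mathrm{op}}
\newcommand{\nun}{\mathrm{nu}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On the homotopy type and the operations on integer chains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

How much of a space $X$ is recorded by the operations on its integer
chains? The comultiplication, the $\smallsmile_i$-coproducts and the
Massey operations are all parts of one structure, the $E_\infty$-coalgebra
$C(X)$. Under some freeness assumptions, Rybnikov \cite{Ry2} recovered from
the first few of them the lower central quotient $G/\gamma_4G$ of
$G=\pi_1X$. This is the invariant that separates his hyperplane
arrangements \cite{Ry1}; see \cite{PS} for an extension. The rational
theory is that of \cite{Q,Su}.

Here the question is answered for all connected spaces, with no assumptions
on finiteness, nilpotency, or torsion. \emph{The coalgebras $C(X)$ and
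$C(Y)$ are equivalent if and only if $X$ and $Y$ have the same
Bousfield--Kan tower} (Theorem~\ref{tower}). In particular, $C(X)$
determines all the groups $G/\gamma_nG$ (Theorem~\ref{lcs}), and it
determines $X$ among nilpotent spaces. If equivalences are required to be
quasi-isomorphisms on the cobar construction, nothing is lost: \emph{the
simplicial coalgebra of integer chains determines the homotopy type of
every connected space} (Theorem~\ref{all}). This was conjectured by Rivera,
Wierstra, and Zeinalian \cite{RWZ}. All these results come from a
description of the coalgebra maps into $C(Y)$ for nilpotent $Y$
(Theorem~\ref{main}).

The closest earlier result is Mandell's theorem \cite{M2} that integer
cochains determine nilpotent spaces of finite type. We follow his plan of
gluing rational and $p$-adic information in an arithmetic square. The free
loop space in Theorem~\ref{main} also occurs there; compare \cite{T}.
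Bachmann and Burklund \cite{BB} removed the finite type assumption over
$\overline{\ff}_p$, and Riedel \cite{Ri} proved that chain coalgebras lift
uniquely from characteristic $p$. For simplicial coalgebras over a field
see \cite{G,RWZ}. The conjecture of \cite{RWZ} is proved in that paper when
the universal cover has finite type, which excludes even $S^1\vee S^2$.
Integral models that use additional structure or other notions of
equivalence are studied in \cite{An,BH,H,S,Y}. The main new step is
Theorem~\ref{weak}, which reduces an Eilenberg--MacLane space of infinite
rank to $K(\zz,n)$ for all coefficients at once.

We use the language of $\infty$-categories \cite{Lu1}. All limits,
colimits, fibres, and tensor products of complexes are derived unless a
point-set model is specified. Commutative algebras are $E_\infty$-algebras,
and $\Sym$ is the free commutative algebra. Complexes are graded
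homologically, and homology has integer coefficients unless others are
indicated.

\section{Chain coalgebras and their points}

Let $\D$ be the derived $\infty$-category of $\zz$ and let
$\Coalg=\CAlg(\D^{\op})^{\op}$ be the $\infty$-category of
$E_\infty$-coalgebras. Colimits in $\Coalg$ are computed in $\D$, and the
product is the tensor product. The chain functor $C$ from spaces to
$\Coalg$ preserves colimits and finite products. We call
$$
T(Y)=\Map_{\Coalg}(\zz,C(Y))
$$
the space of \emph{points} of $C(Y)$. Every space is a colimit of points,
so
\begin{equation}\label{adj}
\Map_{\Coalg}(C(X),C(Y))\simeq\Map(X,T(Y)).
\end{equation}

If $Y$ is not of finite type, passing to integer cochains loses
information. To keep it, we allow all coefficients simultaneously. This
amounts to working with pro-complexes, a device also used in \cite{BB}.

Let $\D_+\subset\D$ consist of the complexes that are bounded below, and
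put $\A=\operatorname{Ind}(\D_+^{\op})$. We form $\A$ in a larger universe
and enlarge $\D$ accordingly where necessary. The category $\A$ is stable,
presentable and symmetric monoidal, and its tensor product preserves
colimits in each variable \cite[\S4.8.1]{Lu1}. The embedding
$\D_+^{\op}\to\A$, written $M\mapsto h^M$, is fully faithful, exact and
symmetric monoidal. The objects $h^M$ are compact generators.

The functor $P\mapsto h^{P^\vee}$ on perfect complexes extends to a
symmetric monoidal functor $\D\to\A$ preserving colimits. Thus $\A$ is
tensored and enriched over $\D$. For $\Phi\in\A$ and $M\in\D_+$ we write
$$
\Phi(M)=\Hom(h^M,\Phi)\in\D .
$$
This is an exact functor of $M$. Limits, colimits and equivalences in $\A$
are detected on these values. We have $h^N(M)=\Hom(N,M)$ and
$(V\otimes\Phi)(M)=V\otimes\Phi(M)$ for $V\in\D$. The unit $\one=h^{\zz}$
satisfies $\one(M)=M$. Since $\Hom:\A^{\op}\times\A\to\D$ is lax symmetric
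monoidal, so is $M\mapsto\Phi(M)$ for every $\Phi\in\CAlg(\A)$.

A space $Y$ gives the commutative algebra $A_Y=h^{C(Y)}$ in $\A$, with
values $A_Y(M)=C^*(Y;M)$. It is the limit of the constant diagram $\one$
indexed by $Y$, and $A_{Y\times Y'}=A_Y\otimes A_{Y'}$.

\begin{df}
An \emph{algebra of coefficients} is an object $\Phi\in\CAlg(\A)$ such that
$\Phi(M)$ is connective whenever $M$ is. For such $\Phi$ we put
$$
T_\Phi(Y)=\Map_{\CAlg(\A)}(A_Y,\Phi).
$$
\end{df}

For example, a commutative ring $R$ gives the algebra of coefficients
$R\otimes\one$, which we also denote by $R$. We have $T_{\one}=T$. There
are maps
$$
Y\xrightarrow{\ \eta\ }T_\Phi(Y)\xrightarrow{\ \la\ }
V_\Phi(Y):=\Omega^\infty\Phi(C(Y)),
$$
natural in $Y$ and $\Phi$. The map $\eta$ sends $y$ to the composite
$A_Y\to A_{\{y\}}=\one\to\Phi$, and $\la$ forgets the multiplication. Their
composite is the Hurewicz map $\hur:Y\to\Omega^\infty C(Y)$ followed by the
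unit of $\Phi$.

Call a morphism in $\A$ a \emph{$\Phi$-equivalence} if its cone $E$
satisfies $\Hom(E\otimes h^N,\Phi)=0$ for all $N\in\D_+$.

\begin{pr}\label{equiv}
Let $\Phi$ be an algebra of coefficients.
\begin{enumerate}
\item
The $\Phi$-equivalences are closed under composition, colimits, and tensor
products. If a map of commutative algebras $A\to A'$ is a
$\Phi$-equivalence, then
$\Map_{\CAlg(\A)}(A',\Phi)\simeq\Map_{\CAlg(\A)}(A,\Phi)$.
\item
Let $M\in\D_+$ map to a tower $\{M_s\}$ that is uniformly bounded below.
If $H_j(M)\to\{H_j(M_s)\}$ is a pro-isomorphism for each $j$, then
$\colim_s h^{M_s}\to h^M$ is a $\Phi$-equivalence.
\end{enumerate}
\end{pr}

\begin{proof}
The $h^N$ generate $\A$ under colimits. Hence the cone $E$ of a
$\Phi$-equivalence satisfies $\Hom(E\otimes E',\Phi)=0$ for all $E'\in\A$,
and the closure properties follow. In particular, $\Sym$ preserves
$\Phi$-equivalences. By the bar resolution, $\Map_{\CAlg(\A)}(A,\Phi)$ is
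the totalization of a cosimplicial space with terms
$\Map_{\A}(\Sym^{\circ m}A,\Phi)$, $m\ge0$, naturally in $A$. This
proves~(1).

For (2), let $K_s$ be the fibre of $M\to M_s$. We must show that
$\lim_s\Phi(K_s\otimes N)=0$. Fix $j$. Since $\Phi$ preserves connectivity,
there is $m$, independent of $s$, such that
$$
H_j\Phi(K_s\otimes N)=H_j\Phi(\tau_{\le m}K_s\otimes N).
$$
The complexes $\tau_{\le m}K_s$ have homology in a fixed finite range of
degrees, and it is pro-zero in each degree. As $\zz$ has global dimension
one, a composite of two maps in $\D$ that vanish on homology is zero. So
the tower $\{\tau_{\le m}K_s\}$ is pro-zero in the homotopy category, and
$\{H_j\Phi(K_s\otimes N)\}$ is pro-zero. Milnor's exact sequence finishes
the proof.
\end{proof}

\begin{pr}\label{formal}
Let $\Phi$ be an algebra of coefficients.
\begin{enumerate}
\item
If a map from $Y$ to a tower of spaces $\{Y_s\}$ induces pro-isomorphisms
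on all $H_j$, then $T_\Phi(Y)\simeq\lim_sT_\Phi(Y_s)$.
\item
If the cone $M$ of the map $C(Y)\to C(Y')$ induced by $Y\to Y'$ satisfies
$\Phi(M\otimes N)=0$ for all $N\in\D_+$, then
$T_\Phi(Y)\simeq T_\Phi(Y')$.
\item
The functor $T_\Phi$ preserves the point and the fibre sequences
$Y'\to Y\to Z$ with simply connected base $Z$.
\end{enumerate}
\end{pr}

\begin{proof}
Parts (1) and (2) follow from Proposition~\ref{equiv}, because filtered
colimits of commutative algebras are computed in $\A$.

In (3), the algebra of a point is the initial algebra $\one$. The pushout
$A_Y\otimes_{A_Z}\one$ is the realization of the bar construction
$A_{Y\times Z^\bullet}$. Filtering by skeleta, we write it as
$\colim_sh^{M_s}$ with $M_s=\Tot_sC(Y\times Z^\bullet)$. The fibre of
$M_s\to M_{s-1}$ is $C(Y)\otimes(\tilde C(Z)[-1])^{\otimes s}$, which is
$s$-connective. Thus the $M_s$ are connective and their homology stabilizes
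in each degree. By the Eilenberg--Moore theorem \cite{EM}, which in
homology needs no finiteness assumption (see also \cite{Dw}), the stable
value is $H_*(Y')$. So $A_Y\otimes_{A_Z}\one\to A_{Y'}$ is a
$\Phi$-equivalence. Mapping into $\Phi$ gives~(3).
\end{proof}

We now compute the points of Eilenberg--MacLane spaces. Fix $n\ge2$. Let
$K$ be a simplicial Abelian group of type $K(\zz,n)$ and let
$B=\tilde C^*(K;\zz)$ be its reduced cochains, a non-unital commutative
algebra in $\D$. Let $L$ be a free Abelian group with basis
$(e_s)_{s\in S}$, of any cardinality. We make $L$ a non-unital ring by
setting $e_s^2=e_s$ and $e_se_t=0$ for $s\ne t$. Then $\Phi(L)$ is a
non-unital commutative algebra in $\D$ for each $\Phi\in\CAlg(\A)$. Write
$\Map^{\nun}$ for the mapping spaces of such algebras.

We take $K\otimes L$ as the model of $K(L,n)$. A function $c$ on the
simplices of $K$ with $c(0)=0$ gives the $L$-valued function
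$$
\sum_sx_s\otimes e_s\ \longmapsto\ \sum_sc(x_s)e_s
$$
on the simplices of $K\otimes L$; both sums are finite. This assignment is
a map of cosimplicial non-unital commutative rings. Its totalization is a
map of non-unital commutative algebras
$$
u:B\to C^*(K(L,n);L)=A_{K(L,n)}(L),
$$
which takes the fundamental class to the fundamental class.

\begin{thm}\label{weak}
For every algebra of coefficients $\Phi$, composition with $u$ is an
equivalence
$$
T_\Phi(K(L,n))\simeq\Map^{\nun}(B,\Phi(L)).
$$
\end{thm}

\begin{proof}
The functor $\Phi\mapsto\Phi(L)$, from $\CAlg(\A)$ to non-unital
commutative algebras in $\D$, preserves limits and filtered colimits. So it
has a left adjoint $U$. The map $u$ is adjoint to a map
$u':U(B)\to A_{K(L,n)}$, and by Proposition~\ref{equiv} it suffices to
prove that $u'$ is a $\Phi$-equivalence.

Choose a total order on $S$. Let $L_m$ be the free Abelian group on the
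tuples $s_1<\dots<s_m$, with $L_0=\zz$, and let $q_m:L^{\otimes m}\to L_m$
be the projection that kills all other tuples. For any non-unital
commutative algebra $E$, the unit $E\to U(E)(L)$ and the multiplication of
$U(E)$ give maps
$$
E^{\otimes m}\to U(E)(L^{\otimes m})\xrightarrow{\ q_m\ }U(E)(L_m).
$$
Together their adjoints form a map in $\A$
$$
\beta_E:\bigoplus_{m\ge0}E^{\otimes m}\otimes h^{L_m}\to U(E).
$$

\begin{lm}
The map $\beta_E$ is an equivalence.
\end{lm}

\begin{proof}
Both sides commute with sifted colimits in $E$, so we may assume that
$E=\bigoplus_{d>0}\Sym^dV$ is free. By adjunction,
$$
U(E)=\Sym(V\otimes h^L)=\bigoplus_{d\ge0}
\bigl(V^{\otimes d}\otimes h^{L^{\otimes d}}\bigr)_{h\Sigma_d}.
$$
Each $\Sigma_d$-orbit in the basis $S^d$ of $L^{\otimes d}$ contains
exactly one non-decreasing tuple. If this tuple consists of
$s_1<\dots<s_m$ with multiplicities $d_1,\dots,d_m$, its stabilizer is
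$\Sigma_{d_1}\times\dots\times\Sigma_{d_m}$. Hence $L^{\otimes d}$ is the
\emph{finite} direct sum, over the decompositions $d=d_1+\dots+d_m$ into
positive integers, of the modules coinduced from the trivial
$\Sigma_{d_1}\times\dots\times\Sigma_{d_m}$-module $L_m$. The $d$-th
summand of $U(E)$ is therefore
$$
\bigoplus_{d_1+\dots+d_m=d}
\Sym^{d_1}V\otimes\dots\otimes\Sym^{d_m}V\otimes h^{L_m}.
$$
The multiplication $\mu_i:L^{\otimes i}\to L$ is the projection to the
constant tuples. So the projection $L^{\otimes d}\to L_m$ that defines the
term $(d_1,\dots,d_m)$ is
$q_m\circ(\mu_{d_1}\otimes\dots\otimes\mu_{d_m})$. The same map defines
$\beta_E$ on the summand
$\Sym^{d_1}V\otimes\dots\otimes\Sym^{d_m}V$ of $E^{\otimes m}$. Thus
$\beta_E$ is precisely this decomposition.
\end{proof}

It remains to show that $u'\beta_B$ is a $\Phi$-equivalence. Represent
$\tilde C=\tilde C(K)$ by the simplicial Abelian group $\zz[K]/\zz[0]$, and
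put $M_m=\tilde C^{\otimes m}\otimes L_m$. Define $u_m:C(K(L,n))\to M_m$ on
simplices by
$$
\sum_sx_s\otimes e_s\ \longmapsto\ \sum_{s_1<\dots<s_m}
[x_{s_1}]\otimes\dots\otimes[x_{s_m}]\otimes(s_1,\dots,s_m).
$$
Together the $u_m$ give an isomorphism of simplicial Abelian groups
$\zz[K\otimes L]\cong\bigoplus_mM_m$. For finite $S$ this is the expansion
of $(\zz\oplus\tilde C)^{\otimes S}$, and the general case follows by
taking the union over finite subsets. By the definitions of $u$ and
$\beta_B$, the map $u'\beta_B$ is the composite
$$
\bigoplus_mB^{\otimes m}\otimes h^{L_m}\to\bigoplus_mh^{M_m}
\to h^{\bigoplus_mM_m}\simeq A_{K(L,n)},
$$
where the first arrow comes from the evaluation map
$B\otimes\one\to h^{\tilde C}$.

The homology groups of $K$ are finitely generated. So the truncations
$P_s=\tau_{\le s}\tilde C$ are perfect, $B=\colim_sP_s^\vee$, and
$B\otimes\one=\colim_sh^{P_s}$. By Proposition~\ref{equiv} the evaluation
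map is a $\Phi$-equivalence, and hence so is the first arrow. The complex
$M_m$ is $mn$-connective. So Proposition~\ref{equiv}(2) applies to the
tower of quotients $\bigoplus_{m\le s}M_m$ and shows that the second arrow
is a $\Phi$-equivalence.
\end{proof}

\section{Rational, $p$-adic, and integer points}

Denote by $\N$ the $\infty$-category of connected nilpotent spaces with
finitely many non-zero homotopy groups. These groups may be of any size.
For nilpotent $Y$, let $Y_\qq$ be its rationalization, $Y_p$ its
$p$-completion, and $\hat Y=\prod_pY_p$.

We use the following classical facts \cite[Ch.~II, V, VI]{BK}, \cite{DDK}.
The three functors preserve $\N$, simple connectivity, and fibre sequences
in $\N$ with simply connected base. The map $Y\to\hat Y$ is the
localization with respect to the maps that are mod $p$ homology
equivalences for all $p$. If $L$ is free, then
$K(L,n)_p=\lim_iK(L/p^iL,n)$. Finally, there is the arithmetic square
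\begin{equation}\label{arith}
Y\simeq Y_\qq\times_{(\hat Y)_\qq}\hat Y .
\end{equation}

Every space in $\N$ is obtained from the spaces $K(L,n)$, with $L$ free and
$n\ge2$, by repeatedly taking the fibre of a map to a simply connected
space. Indeed, a free resolution $0\to L'\to L\to A\to0$ exhibits $K(A,n)$
as the fibre of $K(L',n+1)\to K(L,n+1)$, and a space in $\N$ has a finite
principal Postnikov tower. Thus, by Proposition~\ref{formal}(3), a natural
map from $Y$ or $\hat Y$ to $T_\Phi(Y)$ is a rationalization (or a
$p$-completion) for all $Y\in\N$ as soon as it is one for $Y=K(L,n)$.

Fix a prime $p$ and put $k=\overline{\ff}_p$. Mandell \cite{M1} presented
the commutative $k$-algebra $C^*(K(\zz/p,n);k)$ by one generator $x$ and
one relation $x=P^0x$. We need the following known consequences for the
algebras $E_i=C^*(K(\zz/p^i,n);k)$; see \cite{M1} and \cite[\S2]{Lu2}.
\begin{enumerate}
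\item[(a)]
$E_i$ is a compact commutative $k$-algebra, and evaluation is an
equivalence $K(\zz/p^i,n)\simeq\Map_k(E_i,k)$.
\item[(b)]
The cotangent complex of $E_i$ over $k$ is zero.
\item[(c)]
$\colim_iE_i\simeq C^*(K(\zz,n);k)$.
\end{enumerate}

Let $W_j$ be the ring of Witt vectors of length $j$ over $k$, and put
$\Psi_p=\lim_jW_j$, the limit being taken in $\CAlg(\A)$. Thus
$\Psi_p(M)=\lim_j(W_j\otimes M)$. This is an algebra of coefficients,
since the tower $H_0(W_j\otimes M)$ is surjective for connective $M$. The
next statement is a form of the results of \cite{BB,Ri}. We deduce it from
Theorem~\ref{weak}.

\begin{pr}\label{padic}
For $Y\in\N$ the map $\eta:Y\to T_{\Psi_p}(Y)$ is a $p$-completion.
\end{pr}

\begin{proof}
We may assume that $Y=K(L,n)$. Let $R_j$ be the ring of functions
$S\sqcup\{\infty\}\to W_j$ that differ from their value at $\infty$ at only
finitely many points. The kernel of evaluation at $\infty$ is
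$W_j\otimes L$. By Theorem~\ref{weak}, the space $T_{W_j}(Y)$ is the fibre,
over the base point of $K$, of the map
\begin{equation}\label{fib}
\Map_{\CAlg(\D)}(C^*(K;\zz),R_j)\to\Map_{\CAlg(\D)}(C^*(K;\zz),W_j).
\end{equation}

The maps $R_{j+1}\to R_j$ and $W_{j+1}\to W_j$ are square-zero extensions.
Their kernels are modules over the $k$-algebras $R_1$ and $W_1=k$
respectively. By (b) and (c), the cotangent complex of $C^*(K;\zz)$ over
$\zz$ vanishes after tensoring with $k$. So maps from $C^*(K;\zz)$ have a
contractible space of lifts along these extensions \cite[\S7.4.1]{Lu1}.
Consequently \eqref{fib} does not depend on $j$, and
$T_{\Psi_p}(Y)=\lim_jT_{W_j}(Y)\simeq T_k(Y)$.

The ring $R_1$ is the filtered colimit of the rings
$k^{S'\sqcup\{\infty\}}$ over finite subsets $S'\subset S$. By (a), the
fibre of $\Map_k(E_i,R_1)\to\Map_k(E_i,k)$ is
$$
\colim_{S'}K(\zz/p^i,n)^{S'}=K(L/p^iL,n).
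$$
By (c), we get $T_k(Y)\simeq\lim_iK(L/p^iL,n)$. The formula for $u$ shows
that $\eta$ maps the $s$-th factor $K\subset K\otimes L$ to the $s$-th
factor of $K(L/p^iL,n)$ by reduction modulo $p^i$. So $\eta$ induces the
completion map $L\to\lim_iL/p^iL$ on $\pi_n$.
\end{proof}

Let $\Psi=\prod_p\Psi_p$. The Frobenius automorphisms $\vphi$ of the Witt
rings define an action of $\zz$ on $\Psi$. Put
$$
\Theta=\Psi^{h\zz},\qquad\Theta_\qq=\qq\otimes\Theta .
$$
The map $1-\vphi$ is surjective on $W_j$, with kernel $\zz/p^j$. Hence
$$
\Theta(M)=\prod_p\lim_j(\zz/p^j\otimes M)
$$
is the derived completion of $M$. Both $\Theta$ and $\Theta_\qq$ are
algebras of coefficients. The cone of $M\to\Theta(M)$ is rational, so in
$\CAlg(\A)$ we have
\begin{equation}\label{unit}
\one\simeq\qq\times_{\Theta_\qq}\Theta .
\end{equation}
Note that $\Theta_\qq$ does not commute with infinite direct sums, and so
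is not given by tensoring with a ring. This is why rings of coefficients
would not suffice for our purpose.

By Proposition~\ref{formal}(2), the functors $T_\Psi$, $T_\Theta$, and
$T_{\Theta_\qq}$ take $Y\to\hat Y$ to an equivalence. So for $Y\in\N$ we
get a natural map
$$
\jmath:\hat Y\xrightarrow{\ \eta\ }T_\Theta(\hat Y)\simeq T_\Theta(Y),
$$
whose composite with $Y\to\hat Y$ is $\eta$. Write $\LL Z=\Map(S^1,Z)$ for
the free loop space and $e:\LL Z\to Z$ for evaluation at the base point of
$S^1$.

\begin{pr}\label{corners}
Let $Y\in\N$.
\begin{enumerate}
\item
There is a natural equivalence $T_\Theta(Y)\simeq\LL\hat Y$ under which
$\jmath$ is the inclusion of the constant loops.
\item
The map $\eta:Y\to T_\qq(Y)$ is a rationalization.
\item
The composite
$\hat Y\xrightarrow{\jmath}T_\Theta(Y)\to T_{\Theta_\qq}(Y)$ is a
rationalization.
\end{enumerate}
\end{pr}

\begin{proof}
By Proposition~\ref{padic}, the map
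$\eta:\hat Y\to T_\Psi(\hat Y)=\prod_pT_{\Psi_p}(\hat Y)$ is an
equivalence. It is naturally $\zz$-equivariant for the trivial action on
$\hat Y$, because it factors through $T_{\one}(\hat Y)$ and $\one$ is the
initial algebra. Passing to homotopy fixed points gives
$T_\Theta(\hat Y)\simeq\Map(B\zz,\hat Y)$, which is~(1).

For (2) and (3) we may assume that $Y=K(L,n)$. Let $\Phi$ be $\qq$ or
$\Theta_\qq$. For any Abelian group $A$, the map $\la$ and the fundamental
class $C(K(A,n))\to A[n]$ give a map
$$
\ell_A:T_\Phi(K(A,n))\to\Omega^\infty\Phi(A[n]).
$$
It is natural in $A$, and $\ell_A\eta$ is induced by the unit
$A\to\Phi(A)$. Under Theorem~\ref{weak}, the map $\ell_L$ is evaluation on
the fundamental class in $B$. Now $\Phi(L)$ is rational, and
$\qq\otimes B$ is the free non-unital commutative $\qq$-algebra on that
class. So $\ell_L$ is an equivalence. For $\Phi=\qq$ this proves~(2).

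For (3), put $\hat L=\Theta(L)$, so that $\hat Y=K(\hat L,n)$. Naturality
for $L\to\hat L$ shows that $\ell_{\hat L}$ is an equivalence when
$\Phi=\Theta_\qq$. The map in (3) is therefore induced by the unit
$\hat L\to\Theta_\qq(\hat L)=\qq\otimes\hat L$.
\end{proof}

We can now assemble the integer points.

\begin{thm}\label{main}
For every connected nilpotent space $Y$ there is a natural equivalence
$$
T(Y)\simeq Y\times_{\hat Y}\LL\hat Y .
$$
The projection $r:T(Y)\to Y$ admits natural homotopies $r\eta\simeq\id$ and
$\la\simeq\hur\circ\,r$.

Consequently, for any space $X$, a coalgebra map $f:C(X)\to C(Y)$
determines a map of spaces $r(f):X\to Y$, naturally in $X$ and $Y$, and the
chain map of $r(f)$ is homotopic to $f$ in $\D$.
\end{thm}

\begin{proof}
We first work with functors on $\N$. By \eqref{unit},
$$
T\simeq T_\qq\times_{T_{\Theta_\qq}}T_\Theta,\qquad
V_{\one}\simeq V_\qq\times_{V_{\Theta_\qq}}V_\Theta .
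$$
Put $P=T_{\Theta_\qq}\times_{V_{\Theta_\qq}}V_\Theta$. The naturality of
$\la$ in the coefficients gives a map $a:T_\Theta\to P$. We identify
$T_\Theta(Y)$ with $\LL\hat Y$ by Proposition~\ref{corners}(1).

\begin{lm}
The natural transformations $a$ and $a\jmath e$ from $T_\Theta$ to $P$ are
homotopic.
\end{lm}

\begin{proof}
Both $T_\Theta$ and $P$ take $Y\to\hat Y$ to an equivalence. As
$Y\mapsto\hat Y$ is a localization of $\N$, we may compute natural
transformations on the full subcategory of spaces with $Y\simeq\hat Y$.
There $T_\Theta=\LL$ is corepresented by the completion $K(\hat\zz,1)$ of
$S^1$. By Yoneda's lemma, the space of natural transformations
$T_\Theta\to P$ is $P(S^1)$. We show that it is connected.

We have
$$
V_\Theta(S^1)=\hat\zz\times K(\hat\zz,1),\qquad
V_{\Theta_\qq}(S^1)=(\qq\otimes\hat\zz)\times K(\qq\otimes\hat\zz,1).
$$
The map $\la\jmath:K(\hat\zz,1)\to V_\Theta(S^1)$ extends the Hurewicz map
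of $S^1$. So it lands in the component of $1$, and on $\pi_1$ it induces an
endomorphism of $\hat\zz$ that is the identity on $\zz$. Such an
endomorphism is the identity, since it preserves the subgroups $m\hat\zz$.
By Proposition~\ref{corners}(3), it follows that
$T_{\Theta_\qq}(S^1)\to V_{\Theta_\qq}(S^1)$ is an equivalence onto the
component of $1$. Since $\hat\zz\to\qq\otimes\hat\zz$ is injective,
$P(S^1)$ is the component of $1$ in $V_\Theta(S^1)$.
\end{proof}

Choose such a homotopy once and for all. It makes
$e:T_\Theta(Y)\to\hat Y$ a natural map over $P(Y)$, and hence over
$T_{\Theta_\qq}(Y)$. Pull it back along $T_\qq(Y)\to T_{\Theta_\qq}(Y)$.
The result is a natural map
$$
r:T(Y)\to T'(Y):=T_\qq(Y)\times_{T_{\Theta_\qq}(Y)}\hat Y
$$
over $P'(Y):=T_\qq(Y)\times_{T_{\Theta_\qq}(Y)}P(Y)$, together with an
equivalence $T(Y)\simeq T'(Y)\times_{\hat Y}\LL\hat Y$. By
Proposition~\ref{corners}(2),(3) and by \eqref{arith}, the natural map
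$Y\to T'(Y)$ is an equivalence. This gives the formula for $T(Y)$.

The maps $\la$ define a map
$P'\to V_\qq\times_{V_{\Theta_\qq}}V_\Theta\simeq V_{\one}$, whose
composite with $T\to P'$ is $\la$. The map $Y\simeq T'(Y)\to P'(Y)$ is the
composite of $\eta$ with $T(Y)\to P'(Y)$. So its composite with
$P'(Y)\to V_{\one}(Y)$ is $\la\eta=\hur$. Since $r$ is a map over $P'$, we
obtain $\la\simeq\hur\circ\,r$. Further, $r\eta$ is a natural endomorphism
of the functor $Y\mapsto Y$, which is corepresented by a point. So
$r\eta\simeq\id$ by Yoneda's lemma.

Now let $Y$ be any connected nilpotent space. Its Postnikov sections lie in
$\N$. Each of $Y$, $\hat Y$, $V_{\one}(Y)$, and $T(Y)$ is the limit of the
corresponding values on these sections; for $T$ this is
Proposition~\ref{formal}(1). So all the assertions pass to the limit.

Finally, let $r(f)$ be the composite of $r$ with the map $X\to T(Y)$ that
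corresponds to $f$ under \eqref{adj}. The composite of the latter map with
$\la$ is the adjoint of $f$ regarded as a map in $\D$. So the last
assertion follows from $\la\simeq\hur\circ\,r$.
\end{proof}

\begin{rem}
For example, $T(S^1)\simeq S^1\times\hat\zz$. Thus $r(f)$ need not induce
$f$ as a map of coalgebras. This already happens for spaces of finite type
\cite{M2}.
\end{rem}

\section{The fundamental group and the homotopy type}

We turn to spaces that need not be nilpotent.

\begin{df}
A \emph{nilpotent tower} for a connected space $X$ is a tower $\{N_s\}$ in
$\N$ together with a map $X\to\lim_sN_s$ that induces a pro-isomorphism
$H_j(X)\to\{H_j(N_s)\}$ for every $j$.
\end{df}

Every connected space has a nilpotent tower: one takes the $s$-th Postnikov
section of the $s$-th stage of the Bousfield--Kan tower $\{\zz_sX\}$. Any
nilpotent tower for $X$ has the same pro-homotopy type as this one, and its
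limit is the completion $\zz_\infty X$ \cite[Ch.~III, \S6]{BK}.

\begin{thm}\label{tower}
Let $X$ and $Y$ be connected spaces. The $E_\infty$-coalgebras $C(X)$ and
$C(Y)$ are equivalent if and only if $X$ and $Y$ have a common nilpotent
tower. In that case $\zz_\infty X\simeq\zz_\infty Y$. If $X$ and $Y$ are
nilpotent, then $C(X)\simeq C(Y)$ if and only if $X\simeq Y$.
\end{thm}

\begin{proof}
Let $f:C(X)\to C(Y)$ be an equivalence and let $\{N_s\}$ be a nilpotent
tower for $Y$. By the naturality of $r$ we get a map
$$
X\to T(Y)\to\lim_sT(N_s)\to\lim_sN_s .
$$
By Theorem~\ref{main}, it induces on homology the composite of $f_*$ with
$H_j(Y)\to\{H_j(N_s)\}$. So $\{N_s\}$ is a nilpotent tower for $X$.

Conversely, let $\{N_s\}$ be a nilpotent tower for both spaces. By
Proposition~\ref{formal}(1) we have a map
$$
X\to\lim_sN_s\to\lim_sT(N_s)\simeq T(Y).
$$
The corresponding coalgebra map $f:C(X)\to C(Y)$ commutes with the maps to
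$C(N_s)$. Hence $H_j(f)$ is a pro-isomorphism between constant towers, that
is, an isomorphism.

If $X$ and $Y$ are nilpotent and $f$ is an equivalence, then $r(f):X\to Y$
is a homology equivalence. It is an equivalence by Dror's theorem \cite{D}.
\end{proof}

For the fundamental group a weaker hypothesis is enough. A map of spaces
that is bijective on $H_1$ and surjective on $H_2$ is called a
pseudo-homeomorphism in \cite{Ry2}. Stallings \cite{St} proved that such a
map preserves the lower central quotients. The same holds when the map is
given only on chains.

\begin{thm}\label{lcs}
Let $X$ and $Y$ be connected spaces with fundamental groups $G$ and $G'$.
Suppose that a coalgebra map $f:C(X)\to C(Y)$ is bijective on $H_1$ and
surjective on $H_2$. Then there are compatible isomorphisms
$$
\rho_n:G/\gamma_nG\to G'/\gamma_nG',\qquad n\ge2,
$$
with $\rho_2=H_1(f)$.
\end{thm}

\begin{proof}
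Put $N_n=K(G'/\gamma_nG',1)$. As above, we get a map $X\to\lim_nN_n$ that
induces on homology the composite of $f_*$ with $H_*(Y)\to H_*(N_n)$. The
tower of groups $G'/\gamma_nG'$ is surjective, so $\lim_nN_n$ is connected,
with fundamental group $\lim_nG'/\gamma_nG'$. We obtain compatible
homomorphisms $\rho_n$ with $\rho_2=H_1(f)$.

Suppose that $\rho_n$ is bijective. The five-term exact sequence and the
surjectivity of $H_2(X)\to H_2(G)$ give the exact rows of the commutative
diagram
$$
\begin{CD}
H_2(X) @>>> H_2(G/\gamma_nG) @>>> \gamma_nG/\gamma_{n+1}G @>>> 0\\
@V{f_*}VV @V{(\rho_n)_*}VV @V{\rho_{n+1}}VV\\
H_2(Y) @>>> H_2(G'/\gamma_nG') @>>> \gamma_nG'/\gamma_{n+1}G' @>>> 0.
\end{CD}
$$
The right square commutes because $(\rho_{n+1},\rho_n)$ is a morphism of
central extensions. The first vertical map is surjective and the second is
bijective, so the third is bijective. Hence $\rho_{n+1}$ is bijective.
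\end{proof}

An acyclic space has the chain coalgebra of a point. To see the whole
homotopy type one therefore needs a finer notion of equivalence, and we
recall the one from \cite{RWZ}.

By a \emph{connected simplicial coalgebra} we mean a simplicial object $E$
in cocommutative counital coalgebras over $\zz$ such that $E_0=\zz$ and all
the groups $E_n$ are flat. The basic example is $\zz X$ for a simplicial
set $X$ with a single vertex. The normalized complex $NE$ is a differential
graded coalgebra under the Alexander--Whitney map. Let $\F(E)$ be its cobar
construction \cite{A}. This is the tensor algebra on the desuspension of
$NE/NE_0$, with differential
$$
\partial[c]=-[\partial c]+\sum(-1)^{\deg a_i}[a_i|b_i],
$$
where $\sum a_i\otimes b_i$ is the reduced coproduct of $c$. A map
$E\to E'$ is an \emph{$\Omega$-quasi-isomorphism} if $\F(E)\to\F(E')$ is a
quasi-isomorphism.

\begin{thm}\label{all}
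Let $X$ and $Y$ be Kan complexes with a single vertex, with universal
covers $\tilde X$ and $\tilde Y$. The following conditions are equivalent.
\begin{enumerate}
\item
$X$ and $Y$ are homotopy equivalent.
\item
There is an isomorphism $\pi_1X\cong\pi_1Y$ with respect to which
$C(\tilde X)$ and $C(\tilde Y)$ are equivalent as $E_\infty$-coalgebras
with a group action.
\item
$C(\Omega X)$ and $C(\Omega Y)$ are equivalent as bialgebras, that is, as
monoids in $\Coalg$.
\item
$\zz X$ and $\zz Y$ are joined by a zigzag of $\Omega$-quasi-isomorphisms
of connected simplicial coalgebras.
\end{enumerate}
\end{thm}

\begin{proof}
Condition (1) implies (2) and (3) by functoriality. It implies (4) because
$\F(\zz X)$ naturally computes the homology of $\Omega X$ for every Kan
complex $X$ with a single vertex \cite{RZ}. Put $G=\pi_1X$.

$(2)\Rightarrow(1)$. By \eqref{adj}, an equivariant equivalence
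$C(\tilde X)\to C(\tilde Y)$ corresponds to an equivariant map
$\tilde X\to T(\tilde Y)$. Since $r$ is natural, the composite
$\tilde X\to T(\tilde Y)\to\tilde Y$ is equivariant. By Theorem~\ref{main}
it is a homology equivalence of simply connected spaces, and hence an
equivalence. Taking homotopy orbits gives $X\simeq Y$.

$(3)\Rightarrow(2)$. Free Abelian groups form an ordinary full monoidal
subcategory of $\D$. So for a set $\Gamma$ the space $T(\Gamma)$ is the set
of group-like elements of $\zz\Gamma$, which is $\Gamma$. The adjunction
\eqref{adj} extends to monoids, because $C$ preserves finite products.
Hence the composite
$$
C(\Omega X)\simeq C(\Omega Y)\to C(\pi_1Y)
$$
is induced by a map of monoids $\Omega X\to\pi_1Y$, that is, by a
homomorphism $G\to\pi_1Y$. On $H_0$ we see that it is bijective. Identify
the two groups by means of it. The given equivalence is then an equivalence
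of bialgebras over $C(G)$.

Now $\tilde X$ is the two-sided bar construction $B(*,\Omega X,G)$, with
$G$ acting on the right. So $C(\tilde X)=B(\zz,C(\Omega X),C(G))$ in
$\Coalg$. The same holds for $Y$, and (2) follows.

$(4)\Rightarrow(2)$. We use the algebraic universal cover of \cite{RWZ},
and include the details. Let $E$ be a connected simplicial coalgebra and
put $H=H_0(\F(E))$. Write $\ep$ for the counit and
$c\mapsto\sum c'\otimes c''$ for the coproduct of $E_n$. Define
$\tau:E_1\to H$ by $\tau(c)=\ep(c)+[c]$. By the formula for $\partial$, the
ring $H$ is the tensor algebra on $E_1$ modulo the relations
\begin{equation}\label{rel}
\tau(s_01)=1,\qquad
\tau(d_1\sigma)=\sum\tau(d_2\sigma')\,\tau(d_0\sigma'')
\quad(\sigma\in E_2).
\end{equation}
The tensor algebra on a coalgebra is a bialgebra, and each relation equates
two coalgebra maps into it. So $H$ is a bialgebra, naturally in $E$, and
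$\tau$ is a coalgebra map. For $E=\zz X$ we get $H=\zz G$. Along the zigzag
in (4) all these bialgebras are thus identified with $\zz G$. Taking
group-like elements identifies $\pi_1Y$ with $G$.

For each term $E$ of the zigzag put $\tilde E_n=E_n\otimes H$. Let the
degeneracies and the faces $d_i$ with $i<n$ act on the first factor, and
put
$$
d_n(c\otimes h)=\sum d_nc'\otimes\tau(d_0^{\,n-1}c'')\,h .
$$
This is the twisted Cartesian product in the category of cocommutative
coalgebras, and the simplicial identities follow from \eqref{rel}. So
$\tilde E$ is a simplicial object in flat cocommutative coalgebras. The
group $G$ acts on it by right multiplication in $H$. For $E=\zz X$ we get
$\tilde E=\zz\tilde X$.

We claim that each map $E\to E'$ in the zigzag induces a quasi-isomorphism
$N\tilde E\to N\tilde E'$. Let $Q(E)=NE\otimes\F(E)$, with the twisted
differential, be the acyclic cobar construction. It is a right
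$\F(E)$-module, and $Q(E)\to\zz$ is a quasi-isomorphism; up to sign, a
contraction sends $1\otimes[c_1|c_2|\dots|c_m]$ to
$c_1\otimes[c_2|\dots|c_m]$ and vanishes on the other summands. The formula
for $d_n$ shows that
$$
N\tilde E=Q(E)\otimes_{\F(E)}H
$$
with the ordinary tensor product. The module $Q(E)$ has an exhaustive
increasing filtration with quotients $NE_n\otimes\F(E)$, and the groups
$NE_n$ are flat. Hence this tensor product computes
$\zz\otimes^{\mathbf L}_{\F(E)}H$. The latter is invariant under
quasi-isomorphisms of differential graded algebras, which proves the claim.

Flat Abelian groups form a full monoidal subcategory of $\D$. So each
$\tilde E$ is a simplicial object of $\Coalg$ with an action of $G$. Its
colimit has underlying complex $N\tilde E$, and the colimit of
$\zz\tilde X$ is $C(\tilde X)$. The zigzag therefore gives an equivariant
equivalence $C(\tilde X)\simeq C(\tilde Y)$.
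\end{proof}

\begin{rem}
If all the groups $H_j(X)$ are finitely generated, then $C(X)$ and the
$E_\infty$-algebra $C^*(X;\zz)$ determine each other by duality. This
applies to the complement of a complex hyperplane arrangement, which is
seldom nilpotent. By Theorems~\ref{tower} and~\ref{lcs}, its integer
cochain algebra determines its Bousfield--Kan tower and every quotient
$G/\gamma_nG$. The invariant $[\la]$ of \cite{Ry2} is the part of this
information that governs $G/\gamma_4G$.
\end{rem}

\end{document}
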